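\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\too}{\longrightarrow}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Xh}{\widehat{X}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\ev}{\mathrm{ev}}
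\newcommand{\id}{\mathrm{Id}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Syzygies of abelian varieties and degrees of curves]{Syzygies of complex abelian varieties and degrees of curves:\\ a linear criterion for property $N_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the syzygies of a complex abelian variety $X$ of dimension $g$ embedded by an ample line bundle $L$. We prove that $L$ satisfies property $N_p$ as soon as every curve on $X$ has degree at least $C_g(p+1)$, where $C_g$ is an explicit constant depending only on $g$. Conversely, property $N_p$ forces every curve to have degree at least $p+3$. The number of linear steps in the resolution of $X$ is therefore determined, up to constants depending only on $g$, by the least degree of a curve. For instance, a polarization of type $(1,\ldots,1,d)$ on an abelian variety of Picard number one satisfies $N_p$ once $d$ exceeds a linear function of $p$, whereas earlier criteria required $d$ to be of order $p^g$. The proof has two parts. The first is an interpolation theorem for theta functions along arbitrary finite subschemes. The second is a vanishing theorem, valid on every smooth complex projective variety, which turns interpolation into linear syzygies at a cost in positivity that does not depend on $p$.
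\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

An ample line bundle $L$ on a complex abelian variety $X$ gives a graded ring of theta functions
\[
\bigoplus_{q \ge 0} H^0(X, L^q).
\]
A classical problem is to describe its generators, its relations, and the higher syzygies among them. The simplest behaviour is measured by the properties $N_p$ of Green and Lazarsfeld. Property $N_0$ says that $L$ defines a projectively normal embedding, $N_1$ says that in addition the ideal is generated by quadrics, $N_2$ says that in addition the relations among these quadrics are generated by linear ones, and so on.

For elliptic curves the answer is complete: a line bundle of degree $d$ satisfies $N_p$ if and only if $d \ge p+3$ \cite{Green}. In any dimension, Pareschi \cite{Pareschi} proved that the $(p+3)$rd power of an ample line bundle satisfies $N_p$. Much subsequent work concerns line bundles that are not powers, such as those of type $(1,\ldots,1,d)$. Lazarsfeld--Pareschi--Popa \cite{LPP} gave a criterion in terms of Seshadri constants, and Caucci \cite{Caucci} gave one in terms of the basepoint-freeness threshold of Jiang--Pareschi \cite{JP}. Criteria involving degrees of abelian subvarieties were developed by K\"uronya--Lozovanu, Ito, Lozovanu, and Jiang \cite{KL,Ito-surfaces,Ito-threefolds,Lozovanu,Jiang}. For a general polarization of type $(1,\ldots,1,d)$ in dimension $g$, Ito \cite{Ito-general} proved $N_p$ when
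\begin{equation}\label{eq:ito}
d \ge \sum_{i=0}^g (p+2)^i.
\end{equation}
On surfaces, Rojas \cite{Rojas} and, most recently, Li--Song--Wang \cite{LSW} reached the bound $d \ge (p+2)^2+1$ for $p \ge 1$.

All of these results require $h^0(X,L)$ to grow at least like $p^g$. For the methods based on Seshadri constants or on the basepoint-freeness threshold this is unavoidable, because both invariants are constrained by the $g$th root of the volume. However, Gross--Popescu \cite{GP} conjectured in 1998 that on a general surface of type $(1,d)$ the correct bound is linear in $p$, namely that $N_p$ holds for $d \ge 2p+8 \ge 10$; see also the discussion in \cite[Section 4]{Ito-general}. To our knowledge, no linear bound has been published in any dimension $g \ge 2$. This leaves open a basic question: what is the order of magnitude of the largest $p$ for which $L$ satisfies $N_p$, and which invariant of $(X,L)$ governs it?

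The main purpose of this paper is to answer this question for all polarized complex abelian varieties. The invariant is the least degree of a curve. In particular, the threshold for a very general polarization of type $(1,\ldots,1,d)$ is linear in $p$ in every dimension.

A further purpose is to isolate the mechanism behind this answer, since much of it is not specific to abelian varieties. It is well known that linear syzygies force finite sets of points to impose independent conditions. We prove a converse in which the line bundle must be enlarged, but only by an amount that does not depend on $p$.

\subsection{Summary of results}

Let $X$ be a complex abelian variety of dimension $g \ge 1$, and let $L$ be an ample line bundle of type $(d_1,\ldots,d_g)$. Set
\[
\delta(L) \coloneqq \min\{L \cdot C : C \subset X \text{ is an irreducible curve}\}
\qquad\text{and}\qquad
c_g \coloneqq \binom{2g-1}{g}.
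\]
We describe the main theorem first, and then the two results from which it is assembled.

\subsubsection{Linear syzygies and degrees of curves}

The main result compares property $N_p$ with $\delta(L)$ in both directions.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
Let $p \ge 0$ be an integer.
\begin{enumerate}[label={\textup{(\arabic*)}}]
\item If $\delta(L) \ge g!\,4^{g^2}(p+1+c_g)$, then $L$ satisfies $N_p$.
\item If $L$ satisfies $N_p$, then $\delta(L) \ge p+3$.
\end{enumerate}
\end{theorem}

The new statement is (1). Statement (2) is a short consequence of a theorem of Eisenbud--Green--Hulek--Popescu \cite{EGHP}, and we include it to show that (1) has the correct order in $p$. There is no genericity assumption, and no separate assumption on the volume of $L$.

When the Picard number is one, the criterion depends only on the largest elementary divisor.

\begin{corollary}[Corollary \ref{cor:picard}]
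Suppose that $X$ has Picard number one. If $d_g \ge 4^{g^2}(p+1+c_g)$, then $L$ satisfies $N_p$. Conversely, if $L$ satisfies $N_p$, then $d_g \ge (p+3)/g!$.
\end{corollary}

This applies to a very general polarized abelian variety of any type. For type $(1,\ldots,1,d)$ and fixed $g$, the number of linear steps is thus of order $d$, while \eqref{eq:ito} provides only about $d^{1/g}$ of them.

Our constants are certainly not optimal. In particular, \eqref{eq:ito} remains the better bound when $p$ is small compared with $g$, and we make no claim about the specific slope proposed by Gross--Popescu. This suggests the following problem.

\begin{problem}
Determine the best possible coefficient of $p$ in Theorem \ref{thm:intro}(1). In particular, decide whether it grows only exponentially with $g$.
\end{problem}

\subsubsection{Interpolation by theta functions}

The proof goes through an invariant of the period lattice. Write $X = V/\Lambda$, let $H$ be the hermitian form of $L$, and let $\Lambda^\perp$ be the dual of $\Lambda$ with respect to $\operatorname{Im} H$. We define the \emph{spectral exponent} $\tau(L)$ to be the infimum of the norms of the nonzero positive semidefinite endomorphisms of $(V,H)$ that map $\Lambda^\perp$ into $\Lambda$. It equals $d_g$ when $X$ has Picard number one, and it always satisfies $\delta(L) \le g!\,\tau(L)$.

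\begin{theorem}[Theorem \ref{thm:interpolation}]
Let $Z \subset X$ be a finite subscheme of length at most $\tau(L)$. Then the restriction map
\[
H^0(X, L \otimes \alpha) \too H^0(Z, (L \otimes \alpha)|_Z)
\]
is surjective for general $\alpha \in \Pic^0(X)$.
\end{theorem}

For type $(1,\ldots,1,d)$ and Picard number one, it follows that a general translate of every finite subscheme imposes the expected number of conditions on $|L|$. The case of general fat points on very general abelian surfaces is due to Zahariuc \cite{Zahariuc}. We also obtain a criterion for $k$-very ampleness that is linear in $k$ (Corollary \ref{cor:kva}); on surfaces, sharp criteria are due to Bauer--Szemberg \cite{BS} and Terakawa \cite{Terakawa}. The proof uses Mukai's Fourier transform \cite{Mukai}. For another recent use of the transforms of finite subschemes, on abelian surfaces, see \cite[Section 7]{Sarkar}.

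\subsubsection{From interpolation to syzygies}

The second ingredient holds on any smooth projective variety. Let $M_L$ be the kernel of the evaluation map $H^0(X,L) \otimes \cO_X \to L$, and set $c_n' \coloneqq \binom{2n-1}{n+1}$.

\begin{theorem}[Theorem \ref{thm:vanishing}]
Let $X$ be a smooth projective variety of dimension $n$, and let $N \ge 1$. Let $\cE$ be a vector bundle of rank $r$ whose sections surject onto every finite subscheme of length at most $N+c_n$, and set $\mu = c_1(\cE)/r$. Let $L$ and $B$ be line bundles, with $L$ globally generated, such that
\[
L - K_X - \mu \qquad\text{and}\qquad B - (1+c_n')K_X - c_n\mu
\]
are ample. Then $H^i(X, \ext^N M_L \otimes B) = 0$ for all $i > 0$.
\end{theorem}

The essential feature is that the coefficients of $\mu$ do not involve $N$.

The translation of this problem into one about diagonals in $X^{N+1}$ goes back to Green \cite{Green} and Inamdar \cite{Inamdar}, and the use of multiplier ideals in that setting is due to Lazarsfeld--Pareschi--Popa \cite{LPP}. The latter argument treats the tensor power $M_L^{\otimes N}$, and spends positivity separately on each of the $N$ diagonals. We keep only the alternating sections, as in the work of Voisin \cite{Voisin} and in Haiman's study of the ideal generated by alternating polynomials \cite{Haiman}. Our main idea is to make all $N$ diagonals singular at once with a single determinant, which evaluates sections on one fat point and $N$ simple points. This determinant also vanishes where the simple points collide. We show that alternating functions vanish there enough to compensate, along every divisorial valuation.

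\subsubsection{The role of the spectral exponent}

The following table collects what is proved about $\tau(L)$:
\[
\begin{array}{c|c}
\text{hypothesis} & \text{conclusion} \\
\hline
\tau(L) \ge \ell & \text{a general translate of } L \text{ separates a given subscheme of length } \ell \\
\tau(L) \ge 4^g(k+1) & L \text{ is } k\text{-very ample} \\
\tau(L) \ge 4^{g^2}(p+1+c_g) & L \text{ satisfies } N_p \\
\tau(L) < (p+3)/g! & L \text{ does not satisfy } N_p
\end{array}
\]

\subsection{Organization of the paper}

Section \ref{sec:prelim} states the results that we take from the literature. Section \ref{sec:exponent} introduces the spectral exponent and relates it to curves. The two ingredients are then proved independently of each other: interpolation in Section \ref{sec:interpolation}, and the vanishing theorem in Section \ref{sec:vanishing}. They are combined in Section \ref{sec:syzygies}.

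\subsection{Notation and conventions}

All varieties are defined over $\C$, and curves are reduced and irreducible. We write line bundles multiplicatively and their numerical classes additively. A vector bundle $\cE$ on $X$ \defn{separates} a finite subscheme $Z \subset X$ if
\[
H^0(X,\cE) \too H^0(Z,\cE|_Z)
\]
is surjective. A line bundle is \defn{$k$-very ample} if it separates every subscheme of length at most $k+1$. If the symmetric group $\fS_N$ acts on a complex vector space $W$, then $W^{\sgn}$ denotes the subspace of alternating elements.

\section{Mathematical preliminaries: abelian varieties, Koszul cohomology, and multiplier ideals}\label{sec:prelim}

Nothing in this section is new. We state each result in the form in which it will be applied. The basic references are \cite{BL} for abelian varieties and \cite{Lazarsfeld} for multiplier ideals.

\subsection{Lattices and polarizations}\label{sec:lattices}

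Let $X = V/\Lambda$ be an abelian variety of dimension $g$. The N\'eron--Severi group of $X$ is the group of hermitian forms on $V$ whose imaginary part is integral on $\Lambda$. Nef classes correspond to positive semidefinite forms and ample classes to positive definite ones. Every effective divisor is nef, and every ample line bundle has a nonzero section and no higher cohomology. Multiplication by $k \ge 1$ is an \'etale Galois cover $[k] : X \to X$ of degree $k^{2g}$, and $[k]^*$ multiplies numerical classes of divisors by $k^2$.

Let $L$ be ample, with hermitian form $H$, and put $E = \operatorname{Im} H$. The dual lattice
\[
\Lambda^\perp \coloneqq \{v \in V : E(v,\Lambda) \subset \Z\}
\]
contains $\Lambda$, and $(\Lambda^\perp)^\perp = \Lambda$. There is a \defn{symplectic basis} $\lambda_1,\ldots,\lambda_g,\mu_1,\ldots,\mu_g$ of $\Lambda$, meaning that $E(\lambda_i,\lambda_j) = E(\mu_i,\mu_j) = 0$ and $E(\lambda_i,\mu_j) = d_i\delta_{ij}$ with $d_1 \mid \cdots \mid d_g$. The sequence $(d_1,\ldots,d_g)$ is the \defn{type} of $L$. The vectors $\lambda_i/d_i$ and $\mu_i/d_i$ form a basis of $\Lambda^\perp$, and $h^0(X,L) = d_1 \cdots d_g$. The isogeny
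\[
\phi_L : X \too \Xh \coloneqq \Pic^0(X), \qquad x \longmapsto t_x^*L \otimes L^{-1},
\]
is identified with the projection $V/\Lambda \to V/\Lambda^\perp$.

Finally, if $\Theta$ is a principal polarization on an abelian variety of dimension $k$, with hermitian form $H_0$, and $M$ is a class with hermitian form $H_0(u\,\cdot\,,\cdot)$, then
\begin{equation}\label{eq:intersection}
(\Theta + sM)^k = k!\det\nolimits_\C(\id + su).
\end{equation}

\subsection{The Fourier--Mukai transform}\label{sec:FM}

Let $\cP$ be the normalized Poincar\'e bundle on $X \times \Xh$. By Mukai's theorem \cite{Mukai}, the functor
\[
\Phi : D^b(X) \too D^b(\Xh), \qquad \Phi(\cF) = R\mathrm{pr}_{2*}(\mathrm{pr}_1^*\cF \otimes \cP),
\]
is an equivalence. If $\cF$ is an ample line bundle or a sheaf of finite length, then $\Phi(\cF)$ is a vector bundle with fibre $H^0(X,\cF \otimes \alpha)$ at $\alpha$.

The skyscraper sheaf $\cO_q$ at $q \in X$ is sent to the numerically trivial line bundle $\cP_q = \cP|_{\{q\} \times \Xh}$. Hence a sheaf of length $\ell$ is sent to a bundle of rank $\ell$ with numerically trivial determinant. For $L$ ample, \cite[Proposition 3.11]{Mukai} gives
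\begin{equation}\label{eq:mukai}
\phi_L^*\Phi(L) \cong H^0(X,L) \otimes L^{-1}.
\end{equation}

\subsection{Koszul cohomology}

Let $L$ be a very ample line bundle on a projective variety $X$. Regard $R(X,L) = \bigoplus_{q \ge 0} H^0(X,L^q)$ as a graded module over $\Sym H^0(X,L)$, and set
\[
K_{i,q}(X,L) \coloneqq \operatorname{Tor}_i(R(X,L),\C)_{i+q}.
\]
A line bundle $L$ satisfies \defn{property $N_p$} if it is very ample and $K_{i,q}(X,L) = 0$ for all $0 \le i \le p$ and $q \ge 2$.

For any globally generated $L$, the \defn{kernel bundle} $M_L$ is defined by the exact sequence
\[
0 \too M_L \too H^0(X,L) \otimes \cO_X \too L \too 0.
\]
For $q \ge 2$, the group $K_{i,q}(X,L)$ embeds in $H^1(X,\ext^{i+1}M_L \otimes L^{q-1})$. This gives the following criterion; see \cite[Section 1]{EL}.

\begin{lemma}\label{lem:criterion}
Let $L$ be very ample. If $H^1(X,\ext^N M_L \otimes L^j) = 0$ for all $1 \le N \le p+1$ and $j \ge 1$, then $L$ satisfies $N_p$.
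\end{lemma}

In the opposite direction, we use a special case of \cite[Theorem 1.1]{EGHP}.

\begin{theorem}[Eisenbud--Green--Hulek--Popescu]\label{thm:EGHP}
Suppose that $L$ satisfies $N_p$ with $p \ge 1$, and embed $X$ by $|L|$. If $\Pi$ is a linear subspace of dimension at most $p$ and $X \cap \Pi$ is finite, then $\length(X \cap \Pi) \le \dim \Pi + 1$.
\end{theorem}

\subsection{Multiplier ideals}

Let $Y$ be a smooth projective variety. A \defn{divisorial valuation} $v$ on $Y$ is the order of vanishing along a prime divisor $F$ on a smooth birational model $Y' \to Y$. Its \defn{log discrepancy} is
\[
A(v) \coloneqq 1 + \operatorname{ord}_F(K_{Y'/Y}) \ge 1.
\]
Reduced simple normal crossing divisors are log canonical. Therefore, if $z_1,\ldots,z_s$ are part of a regular system of parameters at the generic point of the center of $v$, then
\begin{equation}\label{eq:snc}
A(v) \ge v(z_1) + \cdots + v(z_s).
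\end{equation}

Let $\fb \subset \cO_Y$ be a nonzero ideal sheaf and let $c > 0$ be rational. A regular function $h$ on an open subset of $Y$ is a section of the \defn{multiplier ideal} $\cJ(\fb^c)$ if and only if
\begin{equation}\label{eq:valuative}
v(h) + A(v) > c\,v(\fb)
\end{equation}
for every divisorial valuation $v$ whose center meets that open subset. We use Nadel's vanishing theorem in the form of \cite[Corollary 9.4.15]{Lazarsfeld}.

\begin{theorem}[Nadel]\label{thm:nadel}
Let $\cL$ and $\mathcal{A}$ be line bundles on $Y$. If $\mathcal{A} \otimes \fb$ is globally generated and $\cL - K_Y - c\mathcal{A}$ is ample, then $H^i(Y,\cL \otimes \cJ(\fb^c)) = 0$ for all $i > 0$.
\end{theorem}

\section{The spectral exponent of a polarization}\label{sec:exponent}

Let $(X,L)$ be a polarized abelian variety, with the notation of Section \ref{sec:lattices}. The exponent $d_g$ of the finite group $\Lambda^\perp/\Lambda$ is the least positive scalar that maps $\Lambda^\perp$ into $\Lambda$. In this section we replace scalars by semidefinite operators, and show that an operator of small norm produces a curve of small degree.

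\begin{definition}
A complex linear map $u : V \to V$ is \defn{admissible} if it is nonzero, self-adjoint and positive semidefinite with respect to $H$, and satisfies $u(\Lambda^\perp) \subset \Lambda$. The \defn{spectral exponent} of $L$ is
\[
\tau(L) \coloneqq \inf\{\|u\| : u \text{ is admissible}\},
\]
where $\|u\|$ is the largest eigenvalue of $u$.
\end{definition}

\begin{lemma}\label{lem:picard}
We have $\tau(L) \le d_g$, with equality if $X$ has Picard number one.
\end{lemma}

\begin{proof}
The map $d_g\id$ is admissible. For any admissible $u$, the hermitian form $H(u\,\cdot\,,\cdot)$ has imaginary part $E(u\,\cdot\,,\cdot)$, which is integral on $\Lambda$. It is therefore a N\'eron--Severi class. If the Picard number is one, it follows that $u = t\,\id$ for some $t > 0$. Since $u(\lambda_g/d_g) \in \Lambda$, the number $t/d_g$ is a positive integer.
\end{proof}

Admissible maps will arise from divisors on the dual abelian variety.

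\begin{lemma}\label{lem:divisor}
Let $D$ be a nonzero effective divisor on $\Xh$. If $tL - \phi_L^*D$ is nef, then $\tau(L) \le t$.
\end{lemma}

\begin{proof}
Identify $\Xh$ with $V/\Lambda^\perp$. The class of $D$ is a nonzero positive semidefinite hermitian form, which we write as $H(u\,\cdot\,,\cdot)$. Its imaginary part is integral on $\Lambda^\perp$, so $u(\Lambda^\perp) \subset (\Lambda^\perp)^\perp = \Lambda$. Thus $u$ is admissible. The class $\phi_L^*D$ is given by the same form, so the hypothesis says that $t\,\id - u$ is positive semidefinite.
\end{proof}

We now construct the curves.

\begin{proposition}\label{prop:curves}
We have $\delta(L) \le g!\,\tau(L)$.
\end{proposition}

\begin{proof}
Let $u$ be admissible, let $W$ be its image, and put $k = \dim_\C W \ge 1$. The group $\Gamma \coloneqq u(\Lambda^\perp)$ is contained in $W \cap \Lambda$ and spans $W$ over $\R$, so it is a lattice in $W$. Since $u$ restricts to a positive definite operator on $W$, the formula
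\[
H_W(a,b) \coloneqq H\big((u|_W)^{-1}a, b\big)
\]
defines a positive definite hermitian form on $W$. Let $E_W$ be its imaginary part.

For $v \in V$, the vector $(u|_W)^{-1}uv$ is the orthogonal projection of $v$ to $W$. Hence
\[
E_W(uv,b) = E(v,b) \qquad \text{for all } v \in V \text{ and } b \in W.
\]
It follows that the dual of $\Gamma$ with respect to $E_W$ is $W \cap \Lambda$. In particular, $E_W$ is integral on $\Gamma$. Take a symplectic basis of $\Gamma$ and divide its first $k$ vectors by the corresponding elementary divisors. This produces a lattice $\Gamma_0$ with
\[
\Gamma \subset \Gamma_0 \subset W \cap \Lambda
\]
on which $E_W$ is integral and unimodular. Thus $P \coloneqq W/\Gamma_0$ carries a principal polarization $\Theta$ with form $H_W$, and the inclusion $W \subset V$ induces a finite homomorphism $f : P \to X$.

The form of $f^*L$ is $H|_W = H_W(u\,\cdot\,,\cdot)$. Comparing the coefficients of $s$ in \eqref{eq:intersection}, we obtain
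\[
\Theta^{k-1} \cdot f^*L = (k-1)!\operatorname{tr}(u) \le k!\,\|u\|.
\]
The class $\Theta^{k-1}$ is represented by a nonzero effective $1$-cycle, namely the intersection of $k-1$ general translates of a theta divisor (or $P$ itself if $k=1$). If $C_0$ is a component of this cycle, then $f(C_0)$ is a curve in $X$ and
\[
L \cdot f(C_0) \le f^*L \cdot C_0 \le k!\,\|u\| \le g!\,\|u\|.
\]
Taking the infimum over $u$ proves the proposition.
\end{proof}

\section{Interpolation via the Fourier--Mukai transform}\label{sec:interpolation}

We keep the polarized abelian variety $(X,L)$. Our aim here is to show that the spectral exponent bounds from below the number of conditions that theta functions can interpolate. We first allow a general twist of $L$, and then remove the twist.

\begin{theorem}\label{thm:interpolation}
Let $Z \subset X$ be a finite subscheme of length $\ell \le \tau(L)$. Then $L \otimes \alpha$ separates $Z$ for all $\alpha$ in a dense open subset of $\Xh$.
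\end{theorem}

\begin{proof}
We argue by induction on $\ell$, the case $\ell = 0$ being trivial. Choose a subscheme $Z' \subset Z$ of length $\ell-1$. There are a point $q \in Z$ and an exact sequence
\[
0 \too \cO_q \too L|_Z \too L|_{Z'} \too 0.
\]
Its transform is an exact sequence of vector bundles
\[
0 \too \cP_q \too \cF \overset{\pi}{\too} \cF' \too 0
\]
on $\Xh$, where $\cF$ has rank $\ell$ and $\cF'$ has rank $\ell-1$. Let $\rho : \Phi(L) \to \cF$ be the transform of the restriction map $L \to L|_Z$, and put $\rho' = \pi\rho$. The fibre of $\rho$ at $\alpha$ is the restriction map for $L \otimes \alpha$, so we must show that $\rho$ is generically surjective.

By induction, $\rho'$ is generically surjective. Hence the map
\begin{equation}\label{eq:top}
\ext^{\ell-1}\rho' : \ext^{\ell-1}\Phi(L) \too \det\cF'
\end{equation}
is nonzero. Let $D \ge 0$ be the largest divisor along which it vanishes.

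We claim that $D = 0$. The map \eqref{eq:top} factors through $(\det\cF')(-D)$. Pulling back by $\phi_L$ and using \eqref{eq:mukai}, we get a nonzero map
\[
\ext^{\ell-1}H^0(X,L) \otimes L^{-(\ell-1)} \too \phi_L^*\big((\det\cF')(-D)\big).
\]
Since $\det\cF'$ is numerically trivial, the class $(\ell-1)L - \phi_L^*D$ is represented by an effective divisor (possibly zero), and is therefore nef. If $D$ were nonzero, Lemma \ref{lem:divisor} would give $\tau(L) \le \ell-1$, contrary to the hypothesis. This proves the claim.

Thus $\rho'$ is surjective on an open set $\Omega \subset \Xh$ whose complement has codimension at least two. Suppose that $\rho$ is not generically surjective. On $\Omega$, the kernel of $\rho'$ is a subbundle, and $\rho$ maps it to the line bundle $\cP_q$. This map must be zero, since $\rho$ is surjective wherever it is nonzero. Hence, on $\Omega$, there is a map $\sigma : \cF' \to \cF$ with
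\[
\rho = \sigma\rho' \qquad\text{and}\qquad \pi\sigma = \id.
\]
As $\Xh$ is smooth, $\sigma$ extends to all of $\Xh$, and both identities persist. Then
\[
\theta \coloneqq \id - \sigma\pi : \cF \too \cP_q
\]
restricts to the identity on $\cP_q$ and satisfies $\theta\rho = 0$. Because $\Phi$ is fully faithful, $\theta$ is the transform of a nonzero map $L|_Z \to \cO_q$ whose composition with $L \to L|_Z$ is zero. This is impossible, since $L \to L|_Z$ is a surjection of sheaves.
\end{proof}

For primitive polarizations the theorem gives an exact answer.

\begin{corollary}
Suppose that $X$ has Picard number one and $L$ has type $(1,\ldots,1,d)$. Then, for every finite subscheme $Z \subset X$, a general translate of $Z$ imposes exactly $\min(d,\length Z)$ conditions on $H^0(X,L)$.
\end{corollary}

\begin{proof}
We have $\tau(L) = d = h^0(X,L)$ by Lemma \ref{lem:picard}. Since $\phi_L$ is surjective, a general twist of $L$ is a general translate of $L$. It remains to apply Theorem \ref{thm:interpolation} to a subscheme of $Z$ of length $\min(d,\length Z)$.
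\end{proof}

To remove the twist, we use a standard device, familiar from the theory of continuous global generation \cite{PP}.

\begin{proposition}\label{prop:all}
For every ample line bundle $L'$ on $X$, the bundle $L \otimes L'$ separates every finite subscheme of length at most $\tau(L)$.
\end{proposition}

\begin{proof}
Let $Z$ be such a subscheme, and let $s$ be a nonzero section of $L'$. For general $x \in X$, the section $t_x^*s$ of $L' \otimes \phi_{L'}(x)$ vanishes at no point of $Z$. Since $\phi_{L'}$ is surjective, Theorem \ref{thm:interpolation} shows that, for general $x$, the bundle $L \otimes \phi_{L'}(x)^{-1}$ separates $Z$. Multiplying its sections by $t_x^*s$ gives the result.
\end{proof}

\begin{corollary}\label{cor:kva}
If $\tau(L) \ge 4^g(k+1)$, then $L$ is $k$-very ample.
\end{corollary}

\begin{proof}
Let $Z$ have length at most $k+1$, so that $[2]^{-1}(Z)$ has length at most $\tau(L)$. The bundle $[2]^*L \otimes L^{-1}$ is numerically $3L$, hence ample. By Proposition \ref{prop:all}, the bundle $[2]^*L$ separates $[2]^{-1}(Z)$. Equivalently, $[2]_*[2]^*L$ separates $Z$. The trace map exhibits $L$ as a direct summand of this bundle, so $L$ separates $Z$ as well.
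\end{proof}

\section{Vanishing via determinants}\label{sec:vanishing}

In this section, $X$ is an arbitrary smooth projective variety of dimension $n \ge 1$. Recall that
\[
c_n = \binom{2n-1}{n} \qquad\text{and}\qquad c_n' = \binom{2n-1}{n+1}.
\]
The first number is the length of the fat point $\Spec(\cO_{X,x}/\fm_x^n)$. We will prove the following result.

\begin{theorem}\label{thm:vanishing}
Let $N \ge 1$, and let $\cE$ be a vector bundle of rank $r \ge 1$ on $X$ that separates every finite subscheme of length at most $N+c_n$. Set $\mu \coloneqq c_1(\cE)/r$. Let $L$ be a globally generated line bundle and $B$ a line bundle such that the classes
\begin{equation}\label{eq:ample}
L - K_X - \mu \qquad\text{and}\qquad B - (1+c_n')K_X - c_n\mu
\end{equation}
are ample. Then
\[
H^i(X,\ext^N M_L \otimes B) = 0 \qquad \text{for all } i > 0.
\]
\end{theorem}

The proof has three steps. We express the cohomology in terms of the ideal $\cI$ of a union of diagonals, construct a multiplier ideal $\cJ$ to which Nadel's theorem applies, and show that $\cI$ and $\cJ$ have the same alternating sections. The hypotheses of the theorem are in force until the end of its proof.

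\subsection{Alternating sections}

Let $Y \coloneqq X \times X^N$, with points $(x;y_1,\ldots,y_N)$ and projections $p_0,p_1,\ldots,p_N$. The group $\fS_N$ acts by permuting the $y_i$. Put
\[
\Delta_i \coloneqq \{y_i = x\} \subset Y, \qquad \cI \coloneqq \bigcap_{i=1}^N \cI_{\Delta_i}, \qquad \cL \coloneqq p_0^*B \otimes p_1^*L \otimes \cdots \otimes p_N^*L,
\]
where $\cL$ has its natural $\fS_N$-linearization.

Call an affine open set $U \subset X$ \defn{small} if $\cE$, $L$, and $B$ are trivial on it. Every finite subset of $X$ lies in a small open set, and the intersection of two small open sets is small. Hence $Y$ is covered by finitely many $\fS_N$-stable affine open sets $U^{N+1}$ with $U$ small, and their intersections have the same form. On each of them $\cL$ has an invariant trivialization, so alternating sections of $\cL$ correspond to alternating functions.

\begin{lemma}\label{lem:alternating}
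Let $U$ be small, and let $I \subset \cO(U \times U)$ be the ideal of the diagonal. Every alternating element of $\cI(U^{N+1})$ is a sum of functions of the form
\begin{equation}\label{eq:slater}
\det\big(h_j(x,y_i)\big)_{1 \le i,j \le N}, \qquad h_1,\ldots,h_N \in I.
\end{equation}
Moreover,
\[
H^i(Y,\cL \otimes \cI)^{\sgn} \cong H^i(X,\ext^N M_L \otimes B) \qquad \text{for all } i.
\]
\end{lemma}

\begin{proof}
As a module over the first factor, $\cO(U \times U) = \cO(U) \oplus I$. The ring $\cO(U^{N+1})$ is the $N$th tensor power of this module over $\cO(U)$, and the ideal of $\Delta_i$ is the sum of the summands having $I$ in the $i$th position. Therefore
\begin{equation}\label{eq:tensor}
\cI(U^{N+1}) = I \otimes_{\cO(U)} \cdots \otimes_{\cO(U)} I.
\end{equation}
An alternating tensor is a sum of antisymmetrized pure tensors, which proves the first statement.

Since $\cE$ is globally generated, $\mu$ is nef. Thus $L - K_X$ is ample by \eqref{eq:ample}, and $L$ has no higher cohomology by Kodaira vanishing. Let $\Delta \subset X \times X$ be the diagonal. Pushing forward the sequence
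\[
0 \too \cI_\Delta \otimes \mathrm{pr}_2^*L \too \mathrm{pr}_2^*L \too L|_\Delta \too 0
\]
gives $R\mathrm{pr}_{1*}(\cI_\Delta \otimes \mathrm{pr}_2^*L) = M_L$, concentrated in degree zero. By \eqref{eq:tensor}, the sheaf $\cI$ is the exterior tensor product over $X$ of $N$ copies of $\cI_\Delta$, which is flat over $X$. The K\"unneth formula then yields
\[
Rp_{0*}(\cL \otimes \cI) = M_L^{\otimes N} \otimes B,
\]
with $\fS_N$ permuting the tensor factors. Taking cohomology and then alternating parts proves the second statement.
\end{proof}

\subsection{The determinantal ideal}

Let $J^{n-1}\cE$ be the bundle of $(n-1)$-jets of $\cE$, whose fibre at $x$ is $\cE \otimes \cO_X/\fm_x^n$. It has a filtration with quotients $\cE \otimes \Sym^j\Omega_X$ for $0 \le j \le n-1$. Since $c_1(\Sym^j\Omega_X) = \binom{j+n-1}{n}K_X$, it has rank $rc_n$ and
\begin{equation}\label{eq:jets}
c_1(J^{n-1}\cE) = r(c_n\mu + c_n'K_X).
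\end{equation}
Consider the evaluation map
\[
\ev : H^0(X,\cE) \otimes \cO_Y \too \cV \coloneqq p_0^*J^{n-1}\cE \oplus p_1^*\cE \oplus \cdots \oplus p_N^*\cE.
\]
It is surjective wherever $x,y_1,\ldots,y_N$ are distinct, because $\cE$ separates subschemes of length $c_n+N$. Let $\fb \subset \cO_Y$ be the ideal generated by the minors of $\ev$ of size $\operatorname{rk}\cV$. This ideal is nonzero and $\fS_N$-invariant. Hence so is
\[
\cJ \coloneqq \cJ(\fb^{1/r}).
\]

\begin{lemma}\label{lem:nadel}
We have $H^i(Y,\cL \otimes \cJ) = 0$ for all $i > 0$.
\end{lemma}

\begin{proof}
The sheaf $\det\cV \otimes \fb$ is the image of the exterior power of $\ev$ of degree $\operatorname{rk}\cV$, so it is globally generated. By \eqref{eq:jets},
\[
\cL - K_Y - \tfrac{1}{r}\det\cV = p_0^*\big(B - (1+c_n')K_X - c_n\mu\big) + \sum_{i=1}^N p_i^*(L - K_X - \mu).
\]
This class is ample by \eqref{eq:ample}, and Theorem \ref{thm:nadel} applies.
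\end{proof}

\subsection{Comparison along valuations}

It remains to compare $\cJ$ with $\cI$.

\begin{proposition}\label{prop:compare}
We have $\cJ \subset \cI$. Moreover, for every small open set $U$,
\[
\cJ(U^{N+1})^{\sgn} = \cI(U^{N+1})^{\sgn}.
\]
\end{proposition}

To prove this, we translate the criterion \eqref{eq:valuative} into linear algebra over a discrete valuation ring. Fix a small open set $U$ and a divisorial valuation $v$ on $Y$ whose center meets $U^{N+1}$. Let $R \subset \C(Y)$ be the valuation ring of $v$, with uniformizer $t$ and residue field $\kappa$. The morphism $\Spec R \to U^{N+1}$ amounts to $N+1$ sections of $U_R \to \Spec R$, that is, to homomorphisms of $R$-algebras
\[
x,y_1,\ldots,y_N : S \too R, \qquad \text{where } S \coloneqq \cO(U) \otimes_\C R.
\]
These sections are pairwise distinct over the fraction field $\C(Y)$. Let $\fm \subset S$ be the kernel of $x$. Since $U$ is smooth, $S/\fm^n$ is a free $R$-module of rank $c_n$. Define integers $a_i \ge 0$ by
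\[
y_i(\fm) = t^{a_i}R.
\]
Then $a_i = v(\cI_{\Delta_i})$, because the ideals $y_i(\fm)$ and $\cI_{\Delta_i} \cdot R$ are both generated by the elements $y_i(f) - x(f)$ with $f \in \cO(U)$.

Finally, let $\varepsilon \coloneqq (y_1,\ldots,y_N) : S \to R^N$, and for an ideal $\fa \subset S$ put
\[
\lambda(\fa) \coloneqq \length_R\big(R^N/\varepsilon(\fa)\big).
\]
By the Chinese remainder theorem over $\C(Y)$, this is finite whenever $\fa \supset \fm^n$. The number $\lambda(S)$ measures the collisions of $y_1,\ldots,y_N$ with one another.

The next lemma is where the separation hypothesis controls the ideal $\fb$.

\begin{lemma}\label{lem:order}
We have $v(\fb) = r\lambda(\fm^n)$.
\end{lemma}

\begin{proof}
Let $\bar{S}$ be the image of $S$ in the free $R$-module $Q \coloneqq S/\fm^n \oplus R^N$ of rank $c_n+N$. Since $S$ surjects onto the first summand, we have
\[
Q/\bar{S} \cong R^N/\varepsilon(\fm^n).
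\]
In particular, $\bar{S}$ is free of rank $c_n+N$. Thus $Z \coloneqq \Spec\bar{S}$ is a closed subscheme of $X_R$, finite and flat of degree $c_n+N$ over $R$.

On the Hilbert scheme of subschemes of $X$ of length $c_n+N$, the locus where $\cE$ fails to separate is closed. By hypothesis it has no complex points, so it is empty. Hence $\cE$ also separates the special fibre $Z_\kappa \subset X_\kappa$. By Nakayama's lemma, the map
\[
H^0(X,\cE) \otimes R \too H^0(Z,\cE|_Z) \cong \bar{S}^{\oplus r}
\]
is surjective, where we use a trivialization of $\cE$ on $U$. The pullback of $\ev$ to $\Spec R$ is this map followed by the inclusion $\bar{S}^{\oplus r} \subset Q^{\oplus r}$. Its cokernel therefore has length $r\lambda(\fm^n)$. Over a discrete valuation ring, this length is the valuation of the ideal of maximal minors.
\end{proof}

We next separate the contribution of the fat point from that of the collisions among the $y_i$.

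\begin{lemma}\label{lem:upper}
We have
\[
\lambda(\fm^n) \le \lambda(S) + n\sum_{i=1}^N a_i \qquad\text{and}\qquad A(v) \ge n\sum_{i=1}^N a_i.
\]
\end{lemma}

\begin{proof}
For each $i$, the elements $h \in \fm$ with $v(y_i(h)) > a_i$ form a proper complex subspace of $\fm$. A complex vector space is not a finite union of proper subspaces, so there is $h \in \fm$ with $v(y_i(h)) = a_i$ for all $i$. Coordinatewise multiplication by $\varepsilon(h^n)$ is an injective endomorphism of $R^N$ whose cokernel has length $n\sum_i a_i$. Since $h^nS \subset \fm^n$, we get
\[
\lambda(\fm^n) \le \lambda(h^nS) = \lambda(S) + n\sum_{i=1}^N a_i.
\]

For the second inequality, note that $a_i > 0$ exactly when $\Delta_i$ contains the center of $v$. These $\Delta_i$ are smooth of codimension $n$ and meet transversally. Choosing $n$ local equations for each of them gives part of a regular system of parameters at the generic point of the center. Each equation of $\Delta_i$ has valuation at least $a_i$, so the inequality follows from \eqref{eq:snc}.
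\end{proof}

The term $\lambda(S)$ is accounted for by the vanishing of alternating functions.

\begin{lemma}\label{lem:lower}
Let $\varphi \in \cI(U^{N+1})$ be alternating. Then $v(\varphi) \ge \lambda(S)$, and the inequality is strict if $a_i > 0$ for some $i$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:alternating}, we may assume that $\varphi$ is a determinant as in \eqref{eq:slater}. Substituting the section $x$ in the first variable maps each $h_j \in I$ to an element of $\fm$. Thus $\varphi$, viewed in $R$, is the determinant of $N$ vectors of $\varepsilon(\fm) \subset R^N$. The valuation of this determinant is the colength of the submodule spanned by these vectors. Hence
\[
v(\varphi) \ge \lambda(\fm) \ge \lambda(S).
\]
If $a_i > 0$ for some $i$, then $(1,\ldots,1)$ belongs to $\varepsilon(S)$ but not to $\varepsilon(\fm)$, so $\lambda(\fm) > \lambda(S)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
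First let $v$ be the order of vanishing along $\Delta_i$, so that $A(v) = n$ and $a_i = 1$. Projecting $R^N$ to its $i$th coordinate shows that $\lambda(\fm^n) \ge n$. By Lemma \ref{lem:order}, we have $v(\fb)/r \ge A(v)$. It follows from \eqref{eq:valuative} that every local section of $\cJ$ vanishes on $\Delta_i$. Thus $\cJ \subset \cI$.

Now let $\varphi \in \cI(U^{N+1})$ be alternating, and let $v$ be any divisorial valuation whose center meets $U^{N+1}$. We claim that
\begin{equation}\label{eq:key}
v(\varphi) + A(v) > \lambda(S) + n\sum_{i=1}^N a_i.
\end{equation}
If all $a_i$ are zero, this follows from $v(\varphi) \ge \lambda(S)$ and $A(v) \ge 1$. Otherwise, $v(\varphi) > \lambda(S)$ by Lemma \ref{lem:lower}, and $A(v) \ge n\sum_i a_i$ by Lemma \ref{lem:upper}. This proves the claim.

By Lemmas \ref{lem:order} and \ref{lem:upper}, the right-hand side of \eqref{eq:key} is at least $v(\fb)/r$. Hence $\varphi \in \cJ(U^{N+1})$ by \eqref{eq:valuative}.
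\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Compute cohomology using a finite cover of $Y$ by sets $U^{N+1}$ with $U$ small. By Proposition \ref{prop:compare}, the \v{C}ech complexes of $\cL \otimes \cJ$ and $\cL \otimes \cI$ have the same alternating part. Taking alternating parts is exact in characteristic zero, so
\[
H^i(Y,\cL \otimes \cI)^{\sgn} \cong H^i(Y,\cL \otimes \cJ)^{\sgn}.
\]
The left-hand side is $H^i(X,\ext^N M_L \otimes B)$ by Lemma \ref{lem:alternating}. The right-hand side vanishes for $i > 0$ by Lemma \ref{lem:nadel}.
\end{proof}

The statement is especially simple when the canonical class is numerically trivial.

\begin{corollary}
Suppose that $K_X$ is numerically trivial, and let $L$ be a $(p+c_n)$-very ample line bundle on $X$, where $p \ge 0$. Then $L^m$ satisfies $N_p$ for all $m > c_n$.
\end{corollary}

\begin{proof}
For $1 \le N \le p+1$ and $j \ge 1$, apply Theorem \ref{thm:vanishing} with $\cE = L$, with $L^m$ in place of $L$, and with $B = L^{mj}$. Then apply Lemma \ref{lem:criterion}.
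\end{proof}

\section{Syzygies of abelian varieties}\label{sec:syzygies}

We return to a polarized abelian variety $(X,L)$ of dimension $g$. To apply Theorem \ref{thm:vanishing} to $L$ itself, rather than to a power of $L$, we need a bundle that separates long subschemes although its slope is only a small fraction of $L$. We obtain one as a direct image under an isogeny. This way of representing fractional polarizations goes back to Mukai's semihomogeneous bundles \cite{Mukai-semi} and also underlies \cite{JP}.

\begin{proposition}\label{prop:spectral}
Let $p \ge 0$. If $\tau(L) \ge 4^{g^2}(p+1+c_g)$, then $L$ satisfies $N_p$.
\end{proposition}

\begin{proof}
Since $\tau(L) \ge 2 \cdot 4^g$, Corollary \ref{cor:kva} shows that $L$ is very ample. Put $k = 2^g$ and
\[
\cE \coloneqq [k]_*(L^2).
\]
This is a vector bundle of rank $r = k^{2g} = 4^{g^2}$.

Let $Z \subset X$ be a subscheme of length at most $p+1+c_g$. Then $[k]^{-1}(Z)$ has length at most $\tau(L)$, so it is separated by $L^2$, by Proposition \ref{prop:all} with $L' = L$. The restriction map for $L^2$ and $[k]^{-1}(Z)$ is the same as the restriction map for $\cE$ and $Z$. Hence $\cE$ separates $Z$.

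The bundle $[k]^*\cE$ is the direct sum of the $r$ translates of $L^2$ by the $k$-torsion points. Therefore $k^2c_1(\cE) = 2rL$ numerically, that is,
\[
\mu = \frac{c_1(\cE)}{r} = \frac{2}{4^g}L.
\]
Since $2 \le 2c_g = \binom{2g}{g} < 4^g$, the classes $L - \mu$ and $jL - c_g\mu$ are ample for all $j \ge 1$. As $K_X$ is trivial, Theorem \ref{thm:vanishing} gives
\[
H^1(X,\ext^N M_L \otimes L^j) = 0 \qquad \text{for all } 1 \le N \le p+1 \text{ and } j \ge 1.
\]
The result now follows from Lemma \ref{lem:criterion}.
\end{proof}

Combining this with Section \ref{sec:exponent}, we obtain the main theorem.

\begin{theorem}\label{thm:main}
Let $L$ be an ample line bundle on a complex abelian variety $X$ of dimension $g$, and let $p \ge 0$.
\begin{enumerate}[label={\textup{(\arabic*)}}]
\item If every curve $C \subset X$ satisfies $L \cdot C \ge g!\,4^{g^2}(p+1+c_g)$, then $L$ satisfies $N_p$.
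\item If $L$ satisfies $N_p$, then every curve $C \subset X$ satisfies $L \cdot C \ge p+3$.
\end{enumerate}
\end{theorem}

\begin{proof}
In the situation of (1), Proposition \ref{prop:curves} gives $\tau(L) \ge 4^{g^2}(p+1+c_g)$, and Proposition \ref{prop:spectral} applies.

For (2), embed $X$ by $|L|$. A curve spanning a linear space of dimension $s$ has degree at least $s$, with equality only if it is a rational normal curve. Since $X$ contains no rational curves, a curve on $X$ spanning a space of dimension $s$ has $s \ge 2$ and degree at least $s+1$. This proves (2) for $p=0$.

Suppose that $p \ge 1$. Let $m$ be the least dimension of a linear space containing a curve of $X$. Choose such a space $\Pi$ and a curve $C_0 \subset X \cap \Pi$. Let $\Pi' \subset \Pi$ be a general hyperplane. Then $X \cap \Pi'$ is finite by the minimality of $m$, and
\[
\length(X \cap \Pi') \ge \deg C_0 \ge m+1 > \dim\Pi' + 1.
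\]
By Theorem \ref{thm:EGHP}, we must have $\dim\Pi' > p$, that is, $m \ge p+2$. Every curve on $X$ spans a space of dimension at least $m$, and so has degree at least $m+1 \ge p+3$.
\end{proof}

\begin{corollary}\label{cor:picard}
Suppose that $X$ has Picard number one and $L$ has type $(d_1,\ldots,d_g)$. If
\[
d_g \ge 4^{g^2}(p+1+c_g),
\]
then $L$ satisfies $N_p$. Conversely, if $L$ satisfies $N_p$, then $d_g \ge (p+3)/g!$.
\end{corollary}

\begin{proof}
We have $\tau(L) = d_g$ by Lemma \ref{lem:picard}, so the first statement is Proposition \ref{prop:spectral}. If $L$ satisfies $N_p$, then Theorem \ref{thm:main}(2) and Proposition \ref{prop:curves} give $p+3 \le \delta(L) \le g!\,d_g$.
\end{proof}

Thus, in each dimension, the number of linear steps in the resolution of a polarized abelian variety has the same order of growth as the least degree of a curve on it.

\end{document}
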